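# The isoperimetric problem in $\widetilde{\mathrm{SL}}_2(\mathbb R)$ and in all Berger spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the isoperimetric regions of every volume in all the homogeneous spaces $\mathbb E(\kappa,\tau)$. In $\widetilde{\mathrm{SL}}_2(\mathbb R)$ they are bounded by rotational spheres of constant mean curvature (CMC). The same holds in Berger spheres whose fibre length exceeds an explicit threshold. Below the threshold there is a single transition from spheres to Hopf tori.

## 1. Introduction

Let $M=\mathbb E(\kappa,\tau)$, $\tau>0$, be the simply connected homogeneous 3-manifold that fibres over the simply connected surface of curvature $\kappa$, with a unit vertical Killing field $\xi$ satisfying $\bar\nabla_Y\xi=\tau Y\times\xi$. After scaling there are three cases:

- $\kappa=-1$: the universal cover $\widetilde{\mathrm{SL}}_2(\mathbb R)$;
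- $\kappa=0$: the Heisenberg space $\mathrm{Nil}_3$;
- $\kappa=4$: the Berger sphere with Hopf fibres of length $2\pi\tau$ and volume $|M|=2\pi^2\tau$. It is round when $\tau=1$.

A *ball* is a mean-convex region bounded by an embedded rotational CMC sphere. A *tube* in a Berger sphere is the preimage of a round disc of the base.

**Previous results.** The product spaces ($\tau=0$) were settled by Hsiang–Hsiang [HH] and Pedrosa [Pe]. For the problem with $\tau>0$, see [FM, §4.4]. The best known results are the following.

- Espinar and Mira [EM] recently solved it in $\mathrm{Nil}_3$.
- Torralbo and Urbano [TU] solved it in the Berger spheres with $1/3\le\tau^2<1$.
- Viana [Vi] proved that isoperimetric surfaces in Berger spheres are spheres or tori when $\tau$ is below a non-explicit constant. Torralbo [To] had observed that tubes can beat balls.
- In $\widetilde{\mathrm{SL}}_2(\mathbb R)$, the solution for small volumes and the large-volume asymptotics [MMPR] were known.

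We settle all remaining cases. Let $\tau_1\approx0.408$ be the unique root in $(0,1)$ of
$$1+\frac{\tau^2}{\sqrt{1-\tau^2}}\operatorname{artanh}\sqrt{1-\tau^2}=\pi\tau .$$
In a Berger sphere we identify a region with its complement, so that only volumes $V\le|M|/2$ need be considered.

**Theorem A.** *Up to isometry, the isoperimetric regions of $M$ are the following.*

1. *If $\kappa\le0$, or if $\kappa=4$ and $\tau>\tau_1$, there is exactly one of each volume, and it is a ball.*
2. *If $\kappa=4$ and $\tau\le\tau_1$, there is $V_*\in(0,|M|/2]$ such that the minimizer is a unique ball for $V<V_*$ and the tube for $V_*<V\le|M|/2$. For $V=V_*$ the minimizers are one ball and the tube.*

The volume $V_*$ is the unique zero of an explicit function given in §5.3. With [HH, Pe], Theorem A solves the isoperimetric problem in every simply connected homogeneous 3-manifold with a 4-dimensional isometry group.

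We also prove an analogue of the Ritoré–Ros theorem [RR] that stable CMC tori in space forms are flat.

**Theorem B.** *In a Berger sphere with $\tau<1$, every weakly stable immersed CMC torus covers the boundary of a tube.*

**Method.** The starting point is the key idea of [EM]. One evaluates the index form of a surface of positive genus on the Torralbo–Urbano function of the angle, and controls the result by integral identities for functions of the angle. The proof in [EM] also needs the Heisenberg dilations, which do not exist for $\kappa\ne0$. We replace them by a maximum principle for the isoperimetric profile, in the spirit of [BP, HPRR]. This handles $\kappa<4\tau^2$ (§3).

For the remaining Berger spheres we construct a harmonic Gauss map and combine it with the method of [FLPP] for bounding spectral genus (§4). We then exclude higher genus by continuity in $\tau$ (§5).

## 2. Preliminaries

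For a closed oriented CMC surface $\Sigma$ with unit normal $N$ (outward, if $\Sigma$ is a boundary), put $S=\bar\nabla N$, $2H=\operatorname{tr}S$, and
$$P=|S|^2+\operatorname{Ric}(N),\qquad L=\Delta+P,\qquad Q(f)=-\int fLf .$$
The surface is *weakly stable* if $Q(f)\geq0$ whenever $\int f=0$. We write $A$ for its area, $\gamma$ for its genus, and $I$ for the isoperimetric profile of $M$.

### 2.1. Standard facts

For (S1)–(S3) see [Ro, Ri, MMPR].

**(S1)** Isoperimetric regions exist for every volume. They are compact, with smooth weakly stable CMC boundary. The profile is continuous, and $I(V)\sim(36\pi V^2)^{1/3}$ as $V\to0$.

**(S2)** Let $\Sigma$ bound a minimizer of volume $V$, and let $f>0$ on $\Sigma$. Moving $\Sigma$ with normal speed $f$ gives a smooth function $\psi\ge I$ near $V$ with
$$\psi(V)=I(V),\qquad\psi'(V)=2H,\qquad\psi''(V)=Q(f)\Big/\Big(\int f\Big)^2 .$$

**(S3)** On a closed 3-manifold, suppose metrics converge smoothly and volumes converge in $(0,|M|)$. Then the corresponding minimizers subconverge smoothly to a minimizer.

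**(S4)** Every immersed CMC sphere in $M$ is rotational, and is determined up to isometry by $|H|$ [AR].

**(S5)** (Hersch–Yang–Yau; see [RR].) There is a nonconstant holomorphic map $\Phi:\Sigma\to\mathbb S^2$ of degree at most $\lfloor(\gamma+3)/2\rfloor$ with $\int\Phi=0$.

### 2.2. Identities for the angle function

Put
$$k=\frac\kappa4-\tau^2,\quad a=H^2+\frac\kappa4,\quad h^2=H^2+\tau^2=a-k,\quad D(s)=a-ks^2,\quad G(s)=\int_0^s\frac1{D}.$$
An isoperimetric boundary has $a>0$. Indeed, if $\kappa\le0$, touching it from outside with a vertical circular cylinder gives $2H>\sqrt{-\kappa}$. We assume $a>0$ from now on, so $D>0$ on $[-1,1]$. On $\Sigma$, the symbols $D$ and $G$ mean $D(\nu)$ and $G(\nu)$, where $\nu=\langle N,\xi\rangle$.

Let $T=\xi-\nu N$ and $JY=N\times Y$. The structure equations [Da] give
$$\nabla\nu=ST-\tau JT,\qquad \operatorname{div}T=-2H\nu,\qquad\operatorname{div}JT=2\tau\nu,\qquad L\nu=0. \tag{1}$$
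With $\delta=\det S+\tau^2$, they also give $K=\delta+4k\nu^2$ and $P=4D-2\delta$. Hence
$$\int\nu=0,\qquad \int P=4\int(a+k\nu^2)+8\pi(\gamma-1). \tag{2}$$

The set $\{|\nu|<1\}$ is dense, because $\xi^\perp$ is not integrable. On this set write $N=\sin\theta\,e+\cos\theta\,\xi$, with $e$ a horizontal unit vector and $0<\theta<\pi$. Put
$$E_1=\cos\theta\,e-\sin\theta\,\xi,\qquad E_2=e^\perp:=\xi\times e,\qquad\theta_j=E_j\theta .$$
By (1), $SE_1=\theta_1E_1+(\theta_2+\tau)E_2$. Therefore
$$\delta=2H\theta_1-2\tau\theta_2-|\nabla\theta|^2. \tag{3}$$
The field $Z=-HT+\tau JT$ thus satisfies
$$\operatorname{div}Z=2h^2\nu,\qquad |Z|\le h,\qquad\langle\nabla\nu,\nabla\nu+2Z\rangle=-(1-\nu^2)\delta. \tag{4}$$

On each component of $\Sigma$, the form $Q$ takes a negative value: either $\nu$ is a sign-changing Jacobi function, or $\nu\equiv0$ and $P=4a>0$. Hence weakly stable surfaces are connected.

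Define
$$R=\frac P{2D}-\frac{k|\nabla\nu|^2}{D^2},\qquad\mathcal S(\varphi)=2\pi h^2\int_{-1}^1\frac{\varphi(s)}{D(s)^2}\,ds .$$
The next lemma is our version of the integral formula of [EM].

**Lemma 1.** *If $\Sigma$ is connected and $\varphi\in C^\infty[-1,1]$, then*
$$\int\varphi(\nu)R=2\int\varphi(\nu)+(\gamma-1)\,\mathcal S(\varphi).$$

*Proof.* We first show that, for every smooth $F$,
$$\int\big(\delta F'(\nu)+4k\nu F(\nu)\big)=2\pi(1-\gamma)\big(F(1)-F(-1)\big). \tag{5}$$
If $F=(1-s^2)g$, then by (4) the integrand is $-\operatorname{div}\big(g(\nu)(\nabla\nu+2Z)\big)$. For $F=1$, (5) follows from $\int\nu=0$. For $F=s$, it is Gauss–Bonnet. These cases span all $F$.

By (4), $D^2(2-R)=h^2\delta-2k\langle\nabla\nu,Z\rangle$. Multiply by $F'(\nu)$, where $F'=\varphi/D^2$, integrate the last term by parts, and apply (5). ∎

### 2.3. The rotational spheres

We use the standard model
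$$\Lambda^2(dx^2+dy^2)+\big(dz+\tau\Lambda(y\,dx-x\,dy)\big)^2,\qquad\Lambda^{-1}=1+\tfrac\kappa4(x^2+y^2).$$
For $\kappa=4$ one takes $z$ modulo $2\pi\tau$, and the model omits one fibre.

For $H>0$ and $a>0$, the CMC sphere (see [To]) is the image of the unit sphere $\{(s_1,s_2,s)\}$ under
$$(x,y)=\frac{(s_1,s_2)}{\sqrt{H^2+\tau^2s^2}},\qquad z=z(s)=\int_0^s\frac{Hh^2\,dr}{(H^2+\tau^2r^2)D(r)} .$$
Its angle function is $s$. Its area and its volume, counted with multiplicity, are
$$\mathcal A(H)=\mathcal S(1),\qquad\mathcal V(H)=\frac1{2H}\,\mathcal S\Big(\frac{H^2(1-s^2)}{H^2+\tau^2s^2}\Big). \tag{6}$$

We have $(s/D)'=(a+ks^2)/D^2=2a/D^2-1/D$. Together with the first variation formula $\mathcal A'=2H\mathcal V'$, this gives
$$\mathcal S(a+ks^2)=4\pi,\qquad\mathcal A=\frac{2\pi}a\big(1+h^2G(1)\big),\qquad\mathcal V'=-\frac\pi{a^2}\big(3+(a-3k)G(1)\big). \tag{7}$$
Also $\mathcal V\to0$ as $H\to\infty$. For $\kappa=4$, the family extends to $H=0$, where it is a great sphere, and $\mathcal V(0)=|M|/2$.

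## 3. The case $\kappa<4\tau^2$

Here $k<0$. This case covers $\kappa\le0$ and the Berger spheres with $\tau>1$.

**Proposition 2.** *If $\gamma\ge1$, the positive function $f=1-k\nu G(\nu)$ satisfies*
$$A\,Q(f)\le-2a\Big(\int f\Big)^2.$$

*Proof.* As a function of $s$, $f$ satisfies $f-sf'=a/D$ and $f''=-2ak/D^2$. Since $\Delta\nu=-P\nu$, we get
$$Lf=2aR,\qquad\Delta G=-2\nu R .$$
Put $m=\int(f-1)\ge0$ and $\varepsilon=(\gamma-1)\mathcal S(f-1)\ge0$. Lemma 1 gives
$$-Q(f)\ge2a(2A+2m+\varepsilon),\qquad |k|\int|\nabla G|^2=2\int(f-1)R=2(2m+\varepsilon).$$
By (4), $2h^2m/|k|=-\int\langle\nabla G,Z\rangle$. Cauchy–Schwarz and $|k|<h^2$ now give
$$2m^2\le A(2m+\varepsilon)\le A^2+m^2+A\varepsilon .$$
Hence $(\int f)^2=(A+m)^2\le A(2A+2m+\varepsilon)$, and the claim follows. ∎

The spheres satisfy the opposite strict inequality. Indeed $G(1)<1/a$, so by (7)
$$-a\mathcal V'-\mathcal A=\frac\pi a\big(1-(a+k)G(1)\big)>0. \tag{8}$$

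If $\kappa\le0$, the spheres are embedded. Moreover $-\mathcal V'>2\pi/a^2$, so $\mathcal V\to\infty$ as $a\to0$.

If $\kappa=4$, they are embedded because $z(1)=\tau\arctan(\tau/H)+kHG(1)<\pi\tau/2$. In this case we let negative values of $H$ label the complements of the balls.

In both cases $\mathcal V$ is a diffeomorphism onto $(0,|M|)$. Define $I_B\ge I$ by $I_B(\mathcal V(H))=\mathcal A(H)$. By (8),
$$I_B'=2H,\qquad I_BI_B''>-2a. \tag{9}$$

**Lemma 3.** *If $I_B-I$ has a local maximum at $V$, then every minimizer of volume $V$ is bounded by a sphere. In particular, $I(V)=I_B(V)$.*

*Proof.* Suppose some minimizer has $\gamma\ge1$. Take $\psi$ from (S2), with $f$ as in Proposition 2. Then $I_B-\psi$ has a local maximum at $V$. So $\psi'=I_B'$ there, and the two surfaces have the same $a$. Moreover
$$\psi''\ge I_B''>-2a/I_B\ge-2a/I,$$
which contradicts Proposition 2. The last assertion follows from (S4). ∎

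It now suffices to prove $I=I_B$, since Lemma 3 then applies at every volume. For $\kappa=4$ this is immediate, because $I_B-I\ge0$ vanishes at both ends of $[0,|M|]$. For $\kappa\le0$ we need a rough bound at infinity.

**Lemma 4.** *Let $\ell=\sqrt{-\kappa}\in\{0,1\}$ and $F(V)=I(V)-\ell V$. Put $p=7/10$ if $\ell=0$, and $p=1/4$ if $\ell=1$. Then $F(V)/V^p\to\infty$ as $V\to\infty$.*

*Proof.* For $\ell=0$, this follows from Pansu's inequality $I(V)\ge cV^{3/4}$ [Pa].

For $\ell=1$, write the metric as
$$y^{-2}(dx^2+dy^2)+(dz-2\tau\,dx/y)^2,\qquad y>0.$$
It has the same volume form as the product metric on $\mathbb H^2\times\mathbb R$. Consider a compact smooth region of volume $V$. Let $dA_0$ be the product area element of its boundary, and $(n_1,n_2,n_3)$ the product unit normal in the frame $(y\partial_x,y\partial_y,\partial_z)$. For some $\epsilon=\epsilon(\tau)\in(0,1)$,
$$dA=\sqrt{(n_1+2\tau n_3)^2+n_2^2+n_3^2}\,dA_0\ge\sqrt{(1-\epsilon)n_2^2+\epsilon(n_1^2+n_2^2)+\epsilon n_3^2}\,dA_0 .$$

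Since $\operatorname{div}(y\partial_y)=-1$, we have $\int|n_2|\,dA_0\ge V$. Each slice $\{z=\text{const}\}$ of the region has area $s(z)\le m:=\int|n_3|\,dA_0$. The coarea formula and the isoperimetric inequality of $\mathbb H^2$ give
$$\int\sqrt{n_1^2+n_2^2}\,dA_0\ge\int\sqrt{s^2+4\pi s}\,dz\ge V\sqrt{1+4\pi/m}.$$
By Minkowski's inequality,
$$A^2\ge V^2+\epsilon(4\pi V^2/m+m^2)\ge V^2+\epsilon V^{4/3}.$$
So $F(V)\ge cV^{1/3}$ for large $V$. ∎

Suppose that $I(V_0)<I_B(V_0)$. By Lemma 3, $I_B-I$ has no positive local maximum, so it is positive on $[V_0,\infty)$. Thus all minimizers of volume at least $V_0$ have $\gamma\ge1$, and we may take $V_0$ as large as we like.

Choose $C$ so large that $F(V)-CV^p$ is negative at $V_0$ and smaller still at $V_0+1$. By Lemma 4, this function attains its minimum over $[V_0,\infty)$ at some $V>V_0$. Take $\psi$ at $V$ as in Lemma 3, and put $\chi(v)=\psi(v)-\ell v$. At $V$ we have
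$$\chi=F,\qquad V\chi'=pCV^p>pF,\qquad V\chi''\ge-(1-p)\chi' .$$
Proposition 2 reads $(\ell V+F)\chi''\le-\frac12\chi'(\chi'+2\ell)$. Since $\chi'>0$, these relations give
$$(2-3p)F(V)>2p\,\ell V .$$

For $\ell=0$ this is absurd, because $p>2/3$. For $\ell=1$ it says $F(V)>2V/5$. But $I_B'\to1$, so $F\le I_B-V=o(V)$. This is a contradiction when $V_0$ is large.

Hence $I=I_B$, and Theorem A holds for $\kappa<4\tau^2$.

## 4. Stable tori: proof of Theorem B

From now on $\kappa=4$ and $\tau<1$, so $k=1-\tau^2>0$. Let $\Sigma$ be a weakly stable CMC torus. We must show that $\nu\equiv0$. Define $b\in(0,1)$, $c$, $\vartheta$ and the functions $t,\mu$ by
$$b=\sqrt{k/a}=\tanh\frac c2,\qquad H+i\tau=he^{i\vartheta},\qquad t=b\nu=\tanh\frac\mu2 .$$
Then $h^2=a(1-b^2)$, $D=a(1-t^2)$ and $b^2H^2+\tau^2=1-b^2$. We compute on the dense set $\{|\nu|<1\}$ and extend identities by continuity.

### 4.1. A harmonic Gauss map

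Let $\eta_1,\eta_2$ be dual to $E_1,E_2$, and put
$$\eta=\eta_1+i\eta_2,\qquad\Theta=\theta_1+i\theta_2,\qquad\varrho=\frac{(H+i\tau)\Theta}D-1 .$$
From (3) and (1) we obtain
$$P=2D(1+|\varrho|^2)+\frac{2k|\nabla\nu|^2}D>0,\qquad d(\sin\theta\,\eta)=2i(H-i\tau)\nu\,dA. \tag{10}$$
In particular $R=1+|\varrho|^2$, so Lemma 1 gives $\int|\varrho|^2=A>0$.

Let $p:\Sigma\to\mathbb S^2\subset\mathbb R^3$ be the Hopf projection, scaled to the unit sphere. Regard $e,e^\perp$ as unit tangent vectors at $p$. Then $dp=2(\nu\eta_1e+\eta_2e^\perp)$. The form $\beta=\langle de,e^\perp\rangle_{\mathbb R^3}$ satisfies
$$\langle SY,E_2\rangle=\sin\theta\,\big(\beta(Y)-\tau\langle Y,\xi\rangle\big)-\tau\nu\langle Y,e\rangle ,$$
and therefore
$$\sin\theta\,\beta=(\theta_2+2\tau\nu^2)\eta_1+(2H-\theta_1)\eta_2 .$$

Define a smooth map $n:\Sigma\to\mathbb S^2$ by
$$n=\frac{(\nu-b)p+\sin\theta\,(-bHe+\tau e^\perp)}{1-t}=\cos\phi\,p+\sin\phi\,e',\qquad e'=\frac{-bHe+\tau e^\perp}{\sqrt{1-b^2}} .$$
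Complete $n$ to a frame by $f_1=-\sin\phi\,p+\cos\phi\,e'$ and $f_2=e'^\perp$. Put
$$\mathcal Z=\langle dn,f_1\rangle+i\langle dn,f_2\rangle,\qquad\alpha=\langle df_1,f_2\rangle .$$
The components of $dp$ along $e'$ and $e'^\perp$ are
$$p_1=\frac{2(-Ht\,\eta_1+\tau\eta_2)}{\sqrt{1-b^2}},\qquad p_2=-\frac{2(\tau\nu\,\eta_1+bH\eta_2)}{\sqrt{1-b^2}} .$$
In these terms,
$$\mathcal Z=d\phi+i\sin\phi\,\beta+p_1+i\cos\phi\,p_2,\qquad\alpha=\cos\phi\,\beta-\sin\phi\,p_2 .$$
Using $d\phi/d\theta=\sin\phi/\sin\theta=\sqrt{1-b^2}/(1-t)$, we get
$$\mathcal Z=\sqrt a\,e^{-i\vartheta}\big((1-t)\eta+(1+t)\varrho\,\bar\eta\big). \tag{11}$$

By (10) and the formula for $\alpha$, the forms $d((1-t)\eta)$ and $-i\alpha\wedge(1-t)\eta$ are both equal to
$$\frac i{\sin\theta}\big((b-\nu)\Theta+2(H-i\tau)\nu(1-t)\big)\,dA .$$
So $d+i\alpha$ annihilates $\mathcal Z^{1,0}$. It annihilates $\mathcal Z$ by the structure equation of $\mathbb S^2$. Hence $n$ is harmonic, and its Hopf differential $D\bar\varrho\,\eta^2$ is holomorphic. This differential is nonzero because $\int|\varrho|^2>0$.

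### 4.2. Flat coordinates

Write $\Sigma=\mathbb C/\Gamma$, with $dz^2=e^{2i\vartheta}D\bar\varrho\,\eta^2$. Define $W=\omega/2+i\psi$, with $\omega,\psi$ real, by
$$e^{i\vartheta}\eta=-D^{-1/2}e^{-W}dz .$$
Then $\bar\varrho=e^{2W}$, and the metric is $D^{-1}e^{-\omega}|dz|^2$. Put
$$m=2\sinh\tfrac c2\cosh\tfrac\mu2\sin\theta,\qquad X=me^W,\qquad Y=me^{-W}.$$
The form $Y\,dz$ is a constant multiple of the smooth form $\sin\theta\,\eta$. Thus $\omega,X,Y$ are smooth on all of $\Sigma$.

The definition of $\varrho$ gives $\theta_z=-h^{-1}\sqrt D\cosh W$. Together with (10), this yields
$$X=e^\omega\bar Y,\quad XY=2(\cosh c-\cosh\mu),\quad\mu_z=\tfrac12(X+Y),\quad Y_{\bar z}=-e^{-\omega}\sinh\mu. \tag{12}$$
Differentiating the first two relations gives
$$X_z=\omega_zX-\sinh\mu,\qquad Y_z=-\omega_zY-\sinh\mu,\qquad X_{\bar z}=-e^\omega\sinh\mu. \tag{13}$$
Hence $\mu_{z\bar z}=-\cosh\omega\sinh\mu$. The identity $X_{z\bar z}=X_{\bar zz}$ gives $\omega_{z\bar z}=-\cosh\mu\sinh\omega$. Consequently
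$$w:=\omega+\mu\qquad\text{satisfies}\qquad w_{z\bar z}+\sinh w=0 .$$

By (10), the Jacobi equation is $4v_{z\bar z}+\hat Pv=0$, where
$$\hat P=4(\cosh\omega+\mu_zt_{\bar z})=4\cosh\omega+2(1-t^2)|\mu_z|^2. \tag{14}$$
We shall use the following analogue of Shiffman's function:
$$u=\omega_z-\tfrac t2(X-Y)=w_z-2\sinh\tfrac c2\,\sin\theta\,\cosh(W+\tfrac\mu2). \tag{15}$$
By (12) and (13),
$$u_{\bar z}=-\sinh\omega-\tfrac12t_{\bar z}(X-Y). \tag{16}$$
Differentiate once more, using $4t_{z\bar z}=-\hat Pt$ and $(X-Y)_z=2\omega_z\mu_z$. The result is $4u_{z\bar z}=-\hat Pu$. So $u$ is a complex Jacobi function.

### 4.3. A linear relation between Jacobi functions

**Lemma 5.** *There are constants $q\in\mathbb C\setminus\{0\}$ and $q'\in\mathbb R$ with $\operatorname{Im}(qu)=q't$.*

*Proof.* For $\lambda\in\mathbb C^*$, consider the compatible system $\Psi_z=\mathsf U\Psi$, $\Psi_{\bar z}=\mathsf V\Psi$, where
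$$\mathsf U=\frac12\begin{pmatrix}w_z/2&-\lambda e^{-w/2}\\ \lambda e^{w/2}&-w_z/2\end{pmatrix},\qquad\mathsf V(\lambda)=-\mathsf U(1/\bar\lambda)^* .$$
The ratio $r=\Psi_1/\Psi_2$ satisfies
$$2r_z=w_zr-\lambda(e^{-w/2}+e^{w/2}r^2),\qquad2r_{\bar z}=-w_{\bar z}r-\lambda^{-1}(e^{w/2}+e^{-w/2}r^2). \tag{17}$$
The pair $\varphi=e^{w/4}(\Psi_1,\lambda^{-1}\Psi_2)$ solves a Dirac equation independent of $\lambda$:
$$\varphi_{1,\bar z}=-\tfrac12e^{w/2}\varphi_2,\qquad\varphi_{2,z}=\tfrac12e^{w/2}\varphi_1. \tag{18}$$
In addition,
$$-4(\partial_z^2-w_z\partial_z)\varphi_2=\lambda^2\varphi_2. \tag{19}$$

We use two known theorems.

**Finite type** ([PS]; [Bo, Theorem 8]). For every doubly periodic real solution $w$ of the sinh-Gordon equation, there is a nonzero Laurent polynomial $\zeta=\sum\zeta_j(z)\lambda^j$, with values in $\mathfrak{sl}_2(\mathbb C)$, such that $\zeta_z=[\mathsf U,\zeta]$ and $\zeta_{\bar z}=[\mathsf V,\zeta]$.

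**Plücker estimate** ([FLPP], in genus one and degree zero). On a torus, the solutions of (18) with prescribed multipliers $\pm1$ form a quaternionic vector space. At any point, a subspace of quaternionic dimension $d$ has $d$ distinct vanishing orders $n_0<\dots<n_{d-1}$, and
$$\int e^w\,dx\,dy\ge4\pi\sum_j(n_j-j).$$

By passing to subspaces, we see that complex dimension at least $4$ forces $\int e^w\ge4\pi$: take one section with a zero. Likewise, complex dimension at least $8$ forces $\int e^w\ge16\pi$: take two sections of distinct orders at least $2$ and $3$.

*Step 1: the energy is less than $4\pi$.* By (S5) and stability, $\int P\le\int|d\Phi|^2\le16\pi$. If equality held, $L\Phi=(P-|d\Phi|^2)\Phi$ would be a constant vector, and hence zero. Then $P$ would vanish at the branch points of $\Phi$, contrary to (10). So, by the sinh-Gordon equation and (2),
$$\int e^w\,dx\,dy=\int e^{-w}\,dx\,dy=a\int(1-t)^2\,dA=\frac14\int P\,dA<4\pi. \tag{20}$$

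*Step 2: two special values of $\lambda$.* Let $\lambda_0=e^{-i\vartheta}$. By (11), $\mathcal Z^{1,0}$ never vanishes, and we can rotate $(f_1,f_2)$ to a smooth frame on all of $\Sigma$ in which
$$\mathcal Z=\lambda_0e^{-w/2}dz+\lambda_0^{-1}e^{w/2}d\bar z .$$
Harmonicity then gives $i\alpha=\frac12(w_{\bar z}d\bar z-w_zdz)$. For a fixed unit vector $v\in\mathbb R^3$, put $r=\langle v,f_1+if_2\rangle/(1+\langle v,n\rangle)$. It satisfies
$$dr=-i\alpha r-\tfrac12(\mathcal Z+\bar{\mathcal Z}r^2),$$
which is (17) at $\lambda_0$. Hence all monodromy matrices at $\lambda_0$ are $\pm\mathrm{Id}$.

Next let $\lambda_1=e^{c/2}$ and $r_1=\tan(\theta/2)e^{i\psi}$. This extends to a smooth map $\Sigma\to\mathbb{CP}^1$, because
$$m|r_1|^{\pm1}=2\sinh\tfrac{c\mp\mu}2 .$$
Using $e^{2i\psi}=\bar Y/Y$, (12) and (13), we find
$$(\log|r_1|)_z=-\frac{\sinh c\,\cosh W}m,\qquad i\psi_z=\frac{w_z}2+\frac{\cosh(W+\mu)-\cosh c\,\cosh W}m .$$
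The sum of these equations, and the conjugate of their difference, say that $r_1$ solves (17) at $\lambda_1$.

*Step 3: normalizing $\zeta$.* Choose $\zeta$ so that the difference between its top and bottom degrees is minimal. Then $\zeta(z,\lambda)\ne0$ for all $\lambda\in\mathbb C^*$, since otherwise we could divide by a linear factor.

The top coefficient of $\zeta$ commutes with $\partial_\lambda\mathsf U$. It is a constant multiple of $\partial_\lambda\mathsf U$, because $\det\zeta$ is independent of $z$. The bottom coefficient is likewise off-diagonal and invertible. By subtraction and minimality, $\zeta$ is unique up to a factor $\mathrm{const}\cdot\lambda^j$. In particular it is $\Gamma$-periodic.

The equations for $\zeta$ are preserved by $\zeta(\lambda)\mapsto\sigma_3\zeta(-\lambda)\sigma_3$, where $\sigma_3=\operatorname{diag}(1,-1)$, and by $\zeta(\lambda)\mapsto-\zeta(1/\bar\lambda)^*$. By uniqueness we may therefore assume
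$$\zeta=\sum_{j=-g}^g\zeta_j\lambda^j,\qquad\zeta_{-j}=-\zeta_j^*,$$
where $\zeta_j$ is off-diagonal for $g-j$ even and diagonal for $g-j$ odd.

As a function of $\lambda^2\in\mathbb C^*$, the determinant $\det\zeta$ has $2g$ roots counted with multiplicity. None lies on the unit circle, where $\zeta$ is skew-Hermitian and nonzero. Every monodromy matrix commutes with $\zeta(0,\lambda)$, so it has the form
$$x(\lambda)\,\mathrm{Id}+y(\lambda)\,\zeta(0,\lambda),\qquad x^2+y^2\det\zeta=1, \tag{21}$$
with $x,y$ holomorphic.

*Step 4: $g\le2$.* This is the argument of [FLPP], allowing for multiple roots. Let $\lambda_*$ be a root of $\det\zeta$ of order $d$. Choose $v$ with $\zeta(0,\lambda_*)v\ne0$, and let $\Psi$ be the solution with $\Psi(0,\lambda)=\zeta(0,\lambda)v$.

By (21), each monodromy multiplies $\Psi$ by $\pm1$ modulo $(\lambda-\lambda_*)^d$. So the derivatives $\partial_\lambda^j\varphi|_{\lambda_*}$, $0\le j<d$, solve (18) on $\mathbb C/2\Gamma$. The value $\lambda_0$ contributes two more solutions. Taking one $\lambda_*$ for each root $\lambda_*^2$, we obtain $2g+2$ solutions, and they are independent by (19).

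By (20), the energy on $\mathbb C/2\Gamma$ is less than $16\pi$. Hence $2g+2<8$.

*Step 5: the relation.* Some monodromy matrix at $\lambda_1$ is not scalar. Otherwise $\lambda_1$ and $1/\lambda_1$ would give four independent solutions of (18) on $\Sigma$ with the same multipliers $\pm1$, contradicting (20). Since $r_1$ is periodic, (21) shows that $(r_1,1)^{\mathsf T}$ is an eigenvector of $\zeta(z,\lambda_1)$. Its eigenvalue $y_0$ is constant.

Multiplying $\zeta$ by $(\lambda+\lambda^{-1})^{2-g}$, we may assume that its top term is $2q\lambda^2\partial_\lambda\mathsf U$ with $q\ne0$. The $\lambda^2$-coefficient of $\zeta_z=[\mathsf U,\zeta]$ gives $\zeta_1=qw_z\sigma_3$. For real $\lambda$, the matrix entries of $\zeta$ thus satisfy
$$\zeta_{11}=q\lambda w_z-\bar q\lambda^{-1}w_{\bar z},\qquad\zeta_{12}+\overline{\zeta_{21}}=(\lambda^2-\lambda^{-2})(\bar qe^{w/2}-qe^{-w/2}).$$
At $\lambda_1$, the eigenvector equations give
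$$\bar r_1(\zeta_{12}+\overline{\zeta_{21}})=(y_0-\zeta_{11})|r_1|^2+\overline{y_0+\zeta_{11}} .$$
Take imaginary parts and divide by $1+|r_1|^2$:
$$\nu\operatorname{Im}y_0+(\lambda_1+\lambda_1^{-1})\operatorname{Im}(qw_z)=(\lambda_1^2-\lambda_1^{-2})\sin\theta\,\operatorname{Im}\big(q\cosh(W+\tfrac\mu2)\big).$$
By (15), this is the claimed relation. ∎

### 4.4. Two point reflections

Assume from now on that $t\not\equiv0$. Then $t$ changes sign, by (2).

**Lemma 6.** *There are point reflections $\iota_\pm$ of $\mathbb C/\Gamma$ that preserve $\hat P$ and satisfy $t\circ\iota_\pm=\pm t$. There are points with $\omega=\mu_z=0$, and $\iota_+$ may be centred at any of them.*

*Proof.* Lemma 5 gives $qu_z=\bar q\,\overline{u_{\bar z}}+2iq't_z$. Together with (12), (13), (15) and (16), this expresses all first derivatives of $(\omega,\mu,X,Y,u)$ as smooth functions of $(\omega,\mu,X,Y,u)$. So a solution is determined by its value at one point.

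This system is invariant under $z\mapsto2z_0-z$ combined with either of the substitutions
$$(\omega,\mu,X,Y,u)\mapsto(-\omega,\mu,-Y,-X,u),\qquad(\omega,\mu,X,Y,u)\mapsto(\omega,-\mu,X,Y,-u).$$
Both preserve (14). It therefore suffices to find a point where $\omega=\mu_z=0$ and a point where $\mu=u=0$.

Suppose that $\omega\ne0$ at every critical point of $\mu$. At such a point $X=-Y$ and $|X|=e^\omega|Y|$, so $X=Y=0$ and $\mu=\pm c$. By (13),
$$|\mu_{z\bar z}|=\cosh\omega\,\sinh c>\sinh c=|\mu_{zz}|.$$
Thus all critical points of $\mu$ are nondegenerate extrema, which is impossible on a torus. This gives $\iota_+$.

The Jacobi functions $t$ and $v=\operatorname{Re}(qu)$ are $\iota_+$-invariant. So is the closed form $*(t\,dv-v\,dt)$. Since $\iota_+$ acts as $-1$ on $H^1(\Sigma)$, this form is exact.

If $F=t+iv$ had no zero, wedging this form with $d\arg F$ would give $\int|F|^2|d\arg F|^2=0$. Then $\arg F$ would be constant and $t$ could not change sign. So $F$ has a zero. There $\mu=u=0$ by Lemma 5, and this gives $\iota_-$. ∎

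The translation $\sigma=\iota_+\iota_-$ satisfies $t\circ\sigma=-t$, so it is nontrivial.

### 4.5. The contradiction

Since $Q(1)<0$ and $\Sigma$ is weakly stable, $Q$ has index one. Let $\mathcal K$ be the space of real Jacobi functions. By Courant's theorem, every nonzero element of $\mathcal K$ has exactly two nodal domains. Let $\Pi$ be the orthogonal projection onto $\mathcal K$ in $L^2(dx\,dy)$.

**Lemma 7.** *If $\partial$ is a constant real vector field on $\mathbb C/\Gamma$ and $\Pi(\partial\hat P)=0$, then $\partial\hat P=0$.*

*Proof.* View $M$ as $\mathrm{SU}(2)$ with a left-invariant metric. Take a right-invariant frame that is orthonormal for the round metric. It consists of Killing fields, and their normal components satisfy $v_1^2+v_2^2+v_3^2=1-k\nu^2$. With $v_4=\sqrt k\,\nu$, we get four Jacobi functions with $\sum v_j^2=1$.

By hypothesis, $Q(1,\partial v_j)=\int(\partial\hat P)v_j\,dx\,dy=0$. Since $Q$ has index one and $Q(1)<0$, it follows that $Q(\partial v_j)\ge0$, with equality only if $\partial v_j\in\mathcal K$.

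On the other hand, $(4\partial_z\partial_{\bar z}+\hat P)\partial v_j=-(\partial\hat P)v_j$. Hence
$$\sum_jQ(\partial v_j)=\int\partial\hat P\,\sum_jv_j\,\partial v_j\,dx\,dy=0 .$$
So each $\partial v_j$ lies in $\mathcal K$. Thus $(\partial\hat P)v_j=0$ for all $j$, and $\partial\hat P=0$. ∎

**Lemma 8.** *The space $\mathcal K_0$ of Jacobi functions that are odd under both $\iota_+$ and $\iota_-$ has dimension at most one.*

*Proof.* Suppose $v_1,v_2\in\mathcal K_0$ are independent. We claim that some nonzero combination $v$ has a zero of order at least two.

If not, the field $v_1\nabla v_2-v_2\nabla v_1$ vanishes exactly at the common zeros of $v_1$ and $v_2$, each time with index $+1$. Common zeros exist, namely the fixed points of $\iota_+$. This contradicts the Poincaré–Hopf theorem.

The function $v$ is $\sigma$-invariant, and odd under all the reflections $\sigma^j\iota_+$. Consider the orbit of a multiple zero under the group generated by $\iota_\pm$. If no reflection fixes this zero, the orbit has at least four points. Otherwise the orbit has at least two points, each of odd order at least three. In both cases
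$$\sum_{\text{zeros of }v}(\text{order}-1)\ge4 .$$
On a torus this sum equals the sum of the Euler characteristics of the nodal domains. So $v$ has at least four nodal domains, a contradiction. ∎

For every constant field $\partial$, we have $\Pi(\partial\hat P)\in\mathcal K_0$. By Lemmas 8 and 7, there is a nonzero constant field $\partial_1$ with $\partial_1\hat P=0$.

At the centre of $\iota_+$ we have $\hat P=4$, so $\hat P=4$ along the whole $\partial_1$-line through it. By (14), $\omega=\mu_z=0$ on this line. By Lemma 6, $t$ is invariant under all reflections centred on the line, so $\partial_1t=0$.

Since $t$ is not constant, the $\partial_1$-orbits are closed. The translation $\sigma$ acts on the circle of orbits as a rotation, which is nontrivial because $t\circ\sigma=-t$.

Let $\partial_2$ be a transverse constant field. Then $\Pi(\partial_2\hat P)$ is a $\sigma$-invariant function on this circle. If it were nonzero, it would change sign and so have at least four nodal domains. Hence it vanishes, and $\partial_2\hat P=0$ by Lemma 7.

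So $\hat P\equiv4$, and by (14) $\mu$ is constant. This is a contradiction.

Therefore $\nu\equiv0$, and $\Sigma$ covers the preimage of a curve of constant geodesic curvature. Theorem B is proved. ∎

## 5. Berger spheres with $\tau<1$

The tube of volume $V$ has boundary area $I_T(V)=2\sqrt{V(|M|-V)}$. Its mean curvature is $I_T'/2$, so for a tube
$$I_TI_T''=-4a,\qquad a=\Big(x+\frac1{4x}\Big)^2,\quad\text{where }x=\frac V{I_T(V)}. \tag{22}$$

The Ricci curvature of $M$ is positive, so $I$ is concave by (S2) with $f=1$. It is also symmetric about $|M|/2$. Hence minimizers of volume less than $|M|/2$ have $H\ge0$, and $H$ does not increase as the volume increases.

### 5.1. An estimate for balls

**Lemma 9.** *For $H\ge0$ we have $a\mathcal A>2\pi$. Moreover,*
$$\Big(y+\frac1{4y}\Big)^2\mathcal A>2\pi\qquad\text{whenever }0<y\le\mathcal V/\mathcal A .$$

*Proof.* Let $\rho=\mathcal S(s^2)/\mathcal S(1)$. Since $D^{-2}$ increases with $|s|$, we have $1/3\le\rho<1$. By (7), $\mathcal A=4\pi/(a+k\rho)$. The first claim follows from $k\rho<1\le a$.

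By (6), $2Hy\le1-\rho$. Also $2(1-\rho)^2+\rho^2\le1$ on $[1/3,1]$. Hence
$$8y^2(a+k\rho)<8y^2+2(1-\rho)^2+8y^2\rho\le8y^2+2(1-\rho)^2+\rho^2+16y^4\le(1+4y^2)^2 .$$
This is the second claim. ∎

### 5.2. Higher genus does not occur

By (S5) and (2), a weakly stable surface with $\gamma\ge2$ satisfies
$$aA\le2\pi. \tag{23}$$

Suppose that minimizers with $\gamma\ge2$ exist for some $\tau\in(0,1)$. Let $\tau_*$ be the supremum of these values. Take such minimizers with $\tau_j\to\tau_*$ and volumes $V_j$ at most half of the total volume.

The volumes $V_j$ stay away from zero. Indeed, concavity gives $2H_j\ge(I(2V_j)-I(V_j))/V_j$. The asymptotics in (S1) hold uniformly in $j$, since the metrics converge. So $V_j\to0$ would imply
$$\liminf H_j^2A_j\ge9\pi(2^{2/3}-1)^2>2\pi,$$
contrary to (23).

By (S3), for $\tau=\tau_*$ there is a minimizer with $\gamma\ge2$. Let $V\le|M|/2$, $A$ and $H$ be its volume, boundary area and mean curvature. In particular $\tau_*<1$, since minimizers in the round sphere are geodesic balls.

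Letting $\tau\downarrow\tau_*$ in (S3), we see that for $\tau=\tau_*$ every volume also has a minimizer with $\gamma\le1$. By (S4) and Theorem B, such a minimizer is a tube or is bounded by a rotational sphere.

Apply (S2) with $f=1$ to the minimizer of higher genus. By (2), $A\psi''<-4a$. In view of (22), $I$ cannot coincide with $I_T$ in a neighbourhood of $V$. So spheres minimize at volumes tending to $V$, and by (S3) some ball has volume $V$ and boundary area $A$. We apply Lemma 9 to this ball.

*Case $V=|M|/2$.* Here $A\le I_T(V)=2V$. Taking $y=1/2$ gives $A>2\pi$, which contradicts (23).

*Case $V<|M|/2$.* Take a limit of minimizers with $\gamma\le1$ whose volumes decrease to $V$. It has mean curvature $\tilde H\in[0,H]$, so $(1+\tilde H^2)A\le2\pi$ by (23). By the first part of Lemma 9 it is not a ball. By (22) and the second part, with $y=V/A$, it is not a tube. This is again a contradiction.

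Therefore, for every $\tau<1$, each minimizer is a ball, the complement of a ball, or a tube.

### 5.3. Balls versus tubes

Torralbo and Urbano [TU, §4] proved that the sphere of mean curvature $H$ is weakly stable if and only if
$$3+(a-3k)G(1)=3+(1-3b^2)\frac{\operatorname{artanh}b}b\ge0 .$$
By (7), this means $\mathcal V'(H)\le0$. The expression is positive for $b^2\le1/3$ and strictly decreasing in $b$ after that. So the stable spheres are those with $H\ge H_s$, for some $H_s\ge0$.

On $[H_s,\infty)$ the function $\mathcal V$ is strictly decreasing, and $\mathcal V(H_s)\ge\mathcal V(0)=|M|/2$. Each $V\in(0,|M|/2]$ thus corresponds to exactly one stable sphere, possibly not embedded. Let $I_B(V)$ be its area, and put
$$\mathcal D=I_T^2-I_B^2 .$$
Then $\mathcal D'(\mathcal V(H))=\mathcal G(H):=4|M|-8\mathcal V-4H\mathcal A$. By (7),
$$\mathcal G(0)=0,\qquad\mathcal G'(H)=\frac{16\pi}a(1-b\operatorname{artanh}b),\qquad\mathcal G(\infty)=4|M| .$$
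Since $b$ decreases with $H$, the function $\mathcal G$ changes sign at most once, from negative to positive. Hence $\mathcal D$ first increases strictly from $0$ and then, possibly, decreases strictly. It has at most one zero $V_*$ in $(0,|M|/2]$.

By §5.2, $I(V)\in\{I_B(V),I_T(V)\}$ for each $V$. Also $I\le I_T$, with strict inequality for small $V$. By continuity, $I=I_B<I_T$ on the interval where $\mathcal D>0$, and there the ball is the only minimizer. Where $\mathcal D<0$, the tube is the only minimizer. At $V_*$ both minimize, by (S3).

It remains to decide when $V_*$ exists. The volume fraction of a fixed region does not depend on $\tau$. In terms of the round data $\nu_1$ and $dA_1$, its boundary area satisfies
$$\frac{A}{\tau}=\int\sqrt{1-\nu_1^2+\nu_1^2/\tau^2}\;dA_1. \tag{24}$$
This quantity is nonincreasing in $\tau$. It is constant for tubes and strictly decreasing for a great sphere.

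So the equation $\mathcal A(0)=|M|=I_T(|M|/2)$ has at most one solution $\tau$. By (7), it is the equation defining $\tau_1$.

For $\tau=2/5$ and $H=0$ we have $1.70<G(1)<1.72$, so $\mathcal A(0)>|M|$. For $\tau=1$ we have $\mathcal A(0)<|M|$. Thus $\tau_1\in(2/5,1)$. Moreover $3-1.52\cdot1.72>0$, so $H_s=0$ for all $\tau\ge2/5$. For these $\tau$ we therefore have $I_B(|M|/2)=\mathcal A(0)$.

It follows that $\mathcal D>0$ on $(0,|M|/2]$ when $\tau_1<\tau<1$, and that $V_*=|M|/2$ when $\tau=\tau_1$. By (24), the tube of half volume remains a minimizer for all $\tau<\tau_1$, so $V_*$ exists for these $\tau$ too.

Together with §3 and the classical case $\tau=1$, this proves Theorem A. ∎
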